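\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Khr}{\mathit{Khr}}
\newcommand{\HFK}{\widehat{\mathit{HFK}}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\rank}{rank}

\title{Grid diagrams show that Khovanov homology\\ detects the unknot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of Kronheimer and Mrowka's theorem that only the
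unknot has reduced Khovanov cohomology of rank $1$. From a grid diagram we
build one complex over a polynomial ring, and we specialize it in two ways.
When all the variables are zero, it computes copies of knot Floer homology,
which is known to detect the genus. When one variable is zero, it has a
spectral sequence that starts from the Khovanov complex. The construction
uses only rectangles and a few explicit matrices.
\end{abstract}

\section{Introduction}

\subsection{Statement of results}

Let $\Khr(K)$ denote the reduced Khovanov cohomology of a knot $K$, with
integer coefficients \cite{Kh,KhRed}. For the unknot this group is $\Z$. Our
purpose is to give a simpler proof of the converse, in its strong form.

\begin{theorem}[Kronheimer--Mrowka \cite{KM}]\label{thm:main}
Let $K\subset S^3$ be a knot. If $\Khr(K)$ has rank $1$, then $K$ is
unknotted.
\end{theorem}

The original proof constructs a spectral sequence from $\Khr$ to a singular
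instanton homology, and identifies the latter with a sutured invariant known
to detect the unknot \cite{KMsut}. Two later proofs use the knot Floer
homology $\HFK$ instead. Dowlin \cite{Dowlin} obtained a spectral sequence
from $\Khr$ to $\HFK$ over $\mathbb{Q}$, building on the oriented cube of
resolutions of Ozsv\'ath and Szab\'o \cite{OScube}. Nahm \cite{Nahm} obtained
one over $\Z/2$, by iterating an exact triangle defined with holomorphic
polygons. Cheng's recent refinement of the theorem \cite{Cheng} rests on
Nahm's result. In each case, the long part of the work is to connect Khovanov
cohomology with a Floer theory.

We make that connection by elementary algebra, starting from the grid complex
of \cite{MOS,MOST}. Throughout, $k$ is the field of complex numbers.

\begin{proposition}\label{prop:main}
For every knot $K$ there is a complex $C$ of free modules over a polynomial
ring $P$ in $2n$ variables over $k$, for some $n$, with the following
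properties. Write $\fm$ for the ideal generated by the variables.
\begin{enumerate}
\item[(a)] The homology of $C/\fm C$ has dimension $2^{2n-1}\rank\HFK(K)$.
\item[(b)] For one of the variables, $x_*$, the complex $C/x_*C$ has a finite
filtration whose spectral sequence has $\dim E_2=\rank\Khr(K)$.
\end{enumerate}
\end{proposition}

This gives Dowlin's inequality, which was conjectured by Rasmussen
\cite{Ras}.

\begin{corollary}\label{cor:rank}
Every knot satisfies $\rank\HFK(K)\le\rank\Khr(K)$.
\end{corollary}

\begin{proof}
By (b), the homology of $C/x_*C$ has dimension at most $\rank\Khr(K)$. If $x$
is injective on a complex $C'$, the exact sequence $0\to C'\to C'\to
C'/xC'\to0$ gives $\dim H(C'/xC')\le 2\dim H(C')$. Apply this to each of the
remaining $2n-1$ variables, and compare with (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $K$ has genus $g$, then $\HFK(K)$ has positive rank in Alexander grading
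$g$. This is the genus theorem of Ozsv\'ath and Szab\'o \cite{OSgenus}; for
the statement about rank, see also \cite[Theorems 1.4 and 1.5]{Juhasz}. By
symmetry \cite{OSknots}, the same holds in grading $-g$. So $\rank\HFK(K)\ge2$
when $K$ is knotted, and Corollary~\ref{cor:rank} applies.
\end{proof}

The genus theorem is deep, and it takes the place that \cite{KMsut} has in
the original argument. Apart from it, we quote only the basic facts about grid
complexes listed in sections~\ref{sec:rect} and~\ref{sec:quoted}. None of
these involves Khovanov cohomology. No exact triangle or spectral sequence is
assumed. The complex $C$ is a strictly anticommutative cube, so there are no
higher homotopies to construct, and no invariance or functoriality has to be
proved for it.

Several ingredients have earlier sources. The plan of comparing a Floer theory
with a cube of resolutions is due to Ozsv\'ath and Szab\'o \cite{OSdouble}.
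The closest work to ours is \cite{Dowlin}, where variables are placed at
basepoints of both kinds, an auxiliary matrix factorization cancels the
resulting curvature, and Lee's deformation \cite{Lee} appears at the vertices
of the cube. For curved link Floer complexes in general, see \cite{Zemke}.
Modulo $\fm$, our map $f$ in section~\ref{sec:saddle} is a version of the map
in Manolescu's unoriented skein triangle \cite{Man}. That triangle was carried
over to grids by Wong \cite{Wong}, and iterated in \cite{BL,Wong,BLS}. Baldwin,
Levine and Sarkar \cite{BLS} proposed it as a route to
Corollary~\ref{cor:rank}. Our local calculation deforms Zibrowius's treatment
of the triangle by curved modules over a quiver algebra \cite{Zib}. Closely
related algebras appear in \cite{JKS,OSbord}.

What we add, as far as we know, is the following observation and its use in
the grid complex. A row containing markings $a$ and $b$ contributes $x_ax_b$
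to the square of the differential. One Clifford generator turns this into
\begin{equation}\label{eq:square}
  x_ax_b+\tfrac12(x_a-x_b)^2=\tfrac12x_a^2+\tfrac12x_b^2 .
\end{equation}
Summed over the rows, the right-hand side does not depend on how the markings
are paired. A crossing and its two smoothings can therefore be compared
without setting the variables to zero.

\subsection{Outline}

Section~\ref{sec:grids} recalls the grid complex and modifies it using
\eqref{eq:square}. Section~\ref{sec:crossing} is local: it attaches a module
to each smoothing of a crossing, and writes down an injective map between them
whose cokernel describes the crossing itself. In section~\ref{sec:cubes} we
insert the cone of this map at every crossing, which defines $C$ and proves
part (a) of Proposition~\ref{prop:main}. Section~\ref{sec:unlinks} computes
the vertices and edges of the cube and proves part (b).

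All complexes are graded by $\Z/2$ and have odd differentials. Tensor products
are over $k$, and maps between them obey the Koszul sign rule. Square brackets
denote graded commutators. The word \emph{degree} refers to a separate grading
of modules over $P$, in which each variable has degree $2$.

\section{Grid complexes with weights}\label{sec:grids}

\subsection{Rectangles and signs}\label{sec:rect}

Divide a torus into $n^2$ squares by $n\ge2$ horizontal and $n$ vertical
circles. A \emph{state} is a set of $n$ intersection points, with one on each
circle. It defines a permutation, and so has a parity. A \emph{rectangle} from
$\y$ to $\z$ is an embedded rectangle whose lower-left and upper-right corners
lie in $\y$, whose other corners lie in $\z$, and whose interior contains no
point of $\y$. The two states are required to agree away from the corners.

We use two facts from \cite[sections 2.2 and 4]{MOST}; see also
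\cite[chapters 4 and 15]{OSS}.

\begin{itemize}
\item[(R1)] Rectangles can be given signs $\epsilon(r)=\pm1$ with the following
property. Consider the pairs $(r_1,r_2)$ of consecutive rectangles leading
from $\y$ to $\z$. If $\z\ne\y$, each pair has exactly one partner with the
same $2$-chain $r_1+r_2$, and the partner has the opposite value of
$\epsilon(r_1)\epsilon(r_2)$. If $\z=\y$, then $r_1+r_2$ is a row or a column,
and each row and column occurs once. In this case $\epsilon(r_1)\epsilon(r_2)$
is $1$ for a row and $-1$ for a column.
\item[(R2)] If a set $O$ of squares meets each row and each column once, there
is a function $M_O$ on states with $M_O(\y)-M_O(\z)=1-2\,\#(O\cap r)$ for
every rectangle $r$ from $\y$ to $\z$.
\end{itemize}

Give each square $s$ a weight $w(s)$ in a commutative ring, and let the weight
of a set of squares be the product of their weights. On the free module
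generated by the states, put
\[
  \partial_w\y=\sum_{\z}\ \sum_{r:\,\y\to\z}\epsilon(r)\,w(r)\,\z .
\]
This operator is odd, and (R1) gives
\begin{equation}\label{eq:curv}
  \partial_w^2=\sum_{\text{rows}}w(\text{row})
              -\sum_{\text{columns}}w(\text{column}).
\end{equation}

\begin{lemma}\label{lem:gauge}
Suppose that $\chi$ assigns $\pm1$ to each square, with product $1$ along every
row and every column. Then $\partial_{\chi w}$ is conjugate to $\partial_w$.
\end{lemma}

\begin{proof}
Lift to the plane, and let $\psi(i,j)$ be the product of $\chi$ over
$[0,i]\times[0,j]$. The hypothesis makes $\psi$ periodic, and $\chi(r)$ is the
product of $\psi$ over the four corners of $r$. Now multiply each state by the
product of $\psi$ over its points.
\end{proof}

\begin{lemma}\label{lem:degree}
Suppose that the weights are monomials, and that each row and each column has
weight of degree $4$. Then the states can be given degrees so that
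$\partial_w$ is homogeneous of degree $2$.
\end{lemma}

\begin{proof}
The matrix $(\deg w(s))$ has non-negative integer entries, and all its row and
column sums are $4$. By Hall's theorem it is a sum of four permutation matrices
$O_1,\dots,O_4$. Put $\deg\y=-\frac12\sum_iM_{O_i}(\y)$. Then
$\deg\z-\deg\y=2-\deg w(r)$ by (R2).
\end{proof}

\subsection{Knot Floer homology}\label{sec:quoted}

A \emph{grid diagram} $\Gamma$ is a choice of $2n$ marked squares, two in each
row and two in each column. We call the rows and columns \emph{segments}.
Joining the two markings in each segment, with vertical lines passing over
horizontal ones, gives a planar diagram of a link. Let $\widetilde G(\Gamma)$
be the complex over $k$ in which the markings have weight $0$ and the other
squares have weight $1$. We quote two more facts.

\begin{itemize}
\item[(G1)] If $\Gamma$ represents a knot $K$, then $H(\widetilde G(\Gamma))$
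has dimension $2^{n-1}\rank\HFK(K)$. For the unknot, the dimension is
$2^{n-1}$.
\item[(G2)] If $\Gamma$ represents an unlink, then $H(\widetilde G(\Gamma))$ has
dimension at most $2^{n-1}$.
\end{itemize}

The first is the theorem of \cite{MOS}, with the signs supplied by
\cite{MOST,Sarkar}. For the second, the homology over $\Z/2$ for an unlink of
$\ell$ components has dimension $2^{n-\ell}\cdot2^{\ell-1}$
\cite[chapter 8]{OSS}. The complex is defined over $\Z$, so this bounds the
dimension over $k$.

\subsection{Completing the square}\label{sec:complete}

Let $P$ be the polynomial ring over $k$ with a variable $x_a$ for each marking
$a$. Give the marking $a$ weight $x_a$, and give the other squares weight $1$.
For each segment $e$, order its markings $a,b$ in either way, and put
$\lambda_e=x_a-x_b$.

Choose a $\Z/2$-graded vector space $S$ of dimension $2^n$, with odd operators
$\gamma_e$ such that distinct ones anticommute and
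\begin{equation}\label{eq:cliff}
  \gamma_e^2=\tfrac12\ \text{ if $e$ is a row},\qquad
  \gamma_e^2=-\tfrac12\ \text{ if $e$ is a column}.
\end{equation}
For any two segments, suitable multiples of
$\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ provide such
operators on a space of dimension $2$. A tensor product of $n$ of these spaces
will serve as $S$.

Define $C(\Gamma)$ to be the tensor product of $S$ with the free $P$-module on
the states, and equip it with the operator
\[
  D=\partial_w+\sum_e\lambda_e\gamma_e .
\]
By \eqref{eq:curv} and \eqref{eq:square}, the rows contribute
$\frac12\sum_ax_a^2$ to $D^2$, and the columns contribute the negative of this.
Hence $D^2=0$.

\section{Modules for a crossing}\label{sec:crossing}

\subsection{Standard position}\label{sec:standard}

We shall use a grid diagram $\Gamma$ for $K$ in which every crossing occupies
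a \emph{block} of two rows and four columns, as in the first picture of
Figure~\ref{fig:block}. The markings of a block are numbered $1,2,3,4$ from
left to right. Those numbered $1,3$ lie in the upper row, and $2,4$ lie in the
lower row. The knot leaves the block upwards from $1$ and $4$, and downwards
from $2$ and $3$. Different blocks share no row or column.

To obtain $\Gamma$, start with any diagram of $K$, having $N$ crossings. By a
planar isotopy, make each crossing a very small copy of the model, and make
the rest of the diagram out of horizontal and vertical lines in general
position. Then space the lines evenly.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=.62]
\begin{scope}
\draw[gray!50] (0,0) grid (4,2);
\draw[thick] (.5,2.6)--(.5,1.5)--(2.5,1.5)--(2.5,-.6);
\draw[thick] (1.5,-.6)--(1.5,.5)--(2.3,.5);
\draw[thick] (2.7,.5)--(3.5,.5)--(3.5,2.6);
\foreach \a/\b in {.5/1.5,1.5/.5,2.5/1.5,3.5/.5} \fill (\a,\b) circle (.12);
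\node at (2,-1.3) {crossing};
\end{scope}
\begin{scope}[xshift=5.5cm]
\draw[gray!50] (0,0) grid (4,2);
\draw[thick] (.5,2.6)--(.5,.5)--(1.5,.5)--(1.5,-.6);
\draw[thick] (2.5,-.6)--(2.5,1.5)--(3.5,1.5)--(3.5,2.6);
\foreach \a/\b in {.5/.5,1.5/.5,2.5/1.5,3.5/1.5} \fill (\a,\b) circle (.12);
\node at (2,-1.3) {smoothing $0$};
\end{scope}
\begin{scope}[xshift=11cm]
\draw[gray!50] (0,0) grid (4,2);
\draw[thick] (.5,2.6)--(.5,1.5)--(3.5,1.5)--(3.5,2.6);
\draw[thick] (1.5,-.6)--(1.5,.5)--(2.5,.5)--(2.5,-.6);
\foreach \a/\b in {.5/1.5,1.5/.5,2.5/.5,3.5/1.5} \fill (\a,\b) circle (.12);
\node at (2,-1.3) {smoothing $1$};
\end{scope}
\begin{scope}[xshift=16.5cm]
\draw[gray!50] (0,0) grid (4,2);
\draw[thick] (-.4,1)--(4.4,1);
\foreach \i in {1,2,3,4} {
  \node at (\i-.5,1.5) {$p_{\i}$};
  \node at (\i-.5,.5) {$q_{\i}$};}
\foreach \i/\j in {0/0,1/1,2/2,3/3,4/0} \node at (\i,2.4) {\scriptsize $\j$};
\node at (2,-1.3) {weights};
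\end{scope}
\end{tikzpicture}
\caption{A block, its smoothings, and the weights and labels of
section~\ref{sec:coeff}.}\label{fig:block}
\end{figure}

Both smoothings of the crossing are obtained by moving markings between the two
rows. In smoothing $0$ the lower row contains $1,2$, and in smoothing $1$ it
contains $2,3$. For each $v\in\{0,1\}^N$ we get a grid diagram $\Gamma_v$. Its
planar diagram has no crossings, so it represents an unlink. Each marking stays
in its column, so the same ring $P$ serves for all these diagrams.

\subsection{A quiver algebra}

We want to leave undecided which row each marking lies in. To this end, put
\[
  R=k[x_1,\dots,x_4]\subset k[p_1,\dots,p_4,q_1,\dots,q_4],\qquad x_i=p_iq_i .
\]
Consider the quiver with vertices $j\in\Z/4$ and arrows $p_j\colon j-1\to j$
and $q_j\colon j\to j-1$. Subscripts are read modulo $4$. Each path has a
monomial, the product of its arrows. Let $B(j,j')$ be the $R$-span of the
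monomials of paths from $j$ to $j'$.

A \emph{$B$-module} $Y$ consists of four $R$-modules $Y(j)$ and an $R$-linear
map for each arrow, such that both composites of $p_i$ with $q_i$ are
multiplication by $x_i$. Call a path \emph{monotone} if it uses only $p$'s or
only $q$'s. Deleting backtracks reduces any path to a monomial in the $x_i$
times a monotone path. The result is determined by the initial vertex and the
monomial of the original path. Thus $B(j,j')$ is free over $R$ on the monotone
paths, its elements define maps $Y(j)\to Y(j')$, and these maps compose by
multiplication of polynomials.

Let $F_j$ be the free $B$-module on a generator $e_j$ at the vertex $j$, so that
$F_j(j')=B(j,j')e_j$. We also need three modules which have a copy of $R$ at
each vertex, with the arrows acting as follows:
\begin{equation}\label{eq:table}
\begin{array}{c|cccc|cccc}
 &p_1&p_2&p_3&p_4&q_1&q_2&q_3&q_4\\ \hline
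M_0      &1  &1&x_3 &x_4&x_1&x_2&1  &1\\
M_1      &x_1&1&1   &x_4&1  &x_2&x_3&1\\
M_\times &x_1&1&-x_3&1  &1  &x_2&-1 &x_4
\end{array}
\end{equation}
Read $p_i$ and $q_i$ as the weights of the upper and lower squares in column
$i$ of a block. Then $M_0$ and $M_1$ describe the two smoothings, and
$M_\times$ describes the crossing, apart from two signs.

\begin{lemma}\label{lem:res}
The following maps are injective, with cokernels $M_0$, $M_1$ and $M_\times$
respectively:
\begin{align*}
F_2&\to F_0, & e_2&\mapsto(p_1p_2-q_3q_4)e_0;\\
F_3&\to F_1, & e_3&\mapsto(p_2p_3-q_1q_4)e_1;\\
F_0\oplus F_2&\to F_1\oplus F_3, &
 e_0&\mapsto p_4e_3-q_1e_1,\quad e_2\mapsto p_2e_1+q_3e_3 .
\end{align*}
\end{lemma}

\begin{proof}
Each map is injective because its matrix has non-zero determinant over the
domain $k[p,q]$. In the first cokernel, consider the elements
\[
  e_0,\qquad p_1e_0,\qquad p_1p_2e_0=q_3q_4e_0,\qquad q_4e_0,
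\]
which lie at the vertices $0,1,2,3$. The arrows act on them as in the first row
of \eqref{eq:table}. Their $R$-span is therefore a submodule containing the
generator, so it is the whole cokernel. Sending $e_0$ to $1$ defines a map from
the cokernel to $M_0$. It carries these four elements to a basis, so it is an
isomorphism. The second case is the first with all indices increased by $1$.
The third is proved in the same way, using
\[
  q_1e_1=p_4e_3,\qquad e_1,\qquad p_2e_1=-q_3e_3,\qquad e_3. \qedhere
\]
\end{proof}

\subsection{The two smoothings}

\begin{definition}
A \emph{crossing module} is a $\Z/2$-graded $B$-module, on which the arrows act
evenly, with an odd $B$-linear endomorphism $d$ such that
\[
  d^2=\tfrac12(x_1^2+x_2^2+x_3^2+x_4^2)-p_1p_2p_3p_4-q_1q_2q_3q_4 .
\]
A \emph{collapse} is an even, surjective, $B$-linear map of crossing modules
which commutes with $d$, whose target is free over $R$, and whose kernel has an
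odd $B$-linear endomorphism $h$ with $[d,h]=1$.
\end{definition}

Declare $e_0,e_1$ to be even and $e_2,e_3$ to be odd. Put $T_0=F_0\oplus F_2$
and $T_1=F_1\oplus F_3$, with the odd endomorphisms $\tau$ given by
\begin{align*}
 \tau e_2&=(p_1p_2-q_3q_4)e_0, & \tau e_0&=-(p_3p_4-q_1q_2)e_2,\\
 \tau e_3&=(p_2p_3-q_1q_4)e_1, & \tau e_1&=-(p_1p_4-q_2q_3)e_3 .
\end{align*}
Then $\tau^2+p_1p_2p_3p_4+q_1q_2q_3q_4$ equals $x_1x_2+x_3x_4$ on $T_0$, and
$x_2x_3+x_1x_4$ on $T_1$.

Let $U$ be a $\Z/2$-graded space of dimension $2$, with odd anticommuting
operators $\gamma,\gamma'$ of square $\frac12$. Put
\[
 \sigma_0=(x_1-x_2)\gamma+(x_3-x_4)\gamma',\qquad
 \sigma_1=(x_3-x_2)\gamma+(x_1-x_4)\gamma' .
\]
By \eqref{eq:square}, we obtain two crossing modules
\[
  Y_i=T_i\otimes U,\qquad d=\tau+\sigma_i\qquad(i=0,1).
\]

\begin{lemma}\label{lem:smooth}
For $i=0,1$, there is a collapse from $Y_i$ to $(M_i\otimes U,\sigma_i)$.
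\end{lemma}

\begin{proof}
Map $T_i$ onto $M_i=F_i/\tau F_{i+2}$, using Lemma~\ref{lem:res}. The kernel is
$F_{i+2}\oplus\tau F_{i+2}$, and it contains the image of $\tau$. On this
kernel, let $h$ be zero on the first summand and $\tau^{-1}$ on the second.
Then $[\tau,h]=1$. After tensoring with $U$, the map $h$ anticommutes with
$\sigma_i$, so $[d,h]=1$.
\end{proof}

\subsection{The saddle maps}\label{sec:saddle}

Define $B$-linear maps $\bp$ and $\bq$, each of which interchanges $T_0$ and
$T_1$, by
\[
  \bp\,e_j=p_je_{j-1},\qquad \bq\,e_j=q_{j+1}e_{j+1}.
\]
On $T_0$, the map $\bp$ is odd and $\bq$ is even. On $T_1$ the parities are
reversed. Evaluating on the generators gives
\begin{equation}\label{eq:pq}
\begin{aligned}
 \text{on $T_0$:}\quad&&
 \tau\bp+\bp\tau&=(x_2-x_4)\bq, & \tau\bq-\bq\tau&=(x_3-x_1)\bp;\\
 \text{on $T_1$:}\quad&&
 \tau\bq+\bq\tau&=(x_2-x_4)\bp, & \tau\bp-\bp\tau&=(x_1-x_3)\bq .
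\end{aligned}
\end{equation}
For example,
\[
 (\tau\bp+\bp\tau)e_0
 =\bigl(p_4(p_2p_3-q_1q_4)-p_2(p_3p_4-q_1q_2)\bigr)e_1=(x_2-x_4)q_1e_1 .
\]

Put $\eta=\gamma'-\gamma$. Then $\eta^2=1$, $[\gamma,\eta]=-1$ and
$[\gamma',\eta]=1$, so
\begin{equation}\label{eq:eta}
\begin{gathered}
 \sigma_1-\sigma_0=(x_1-x_3)\eta,\qquad
 [\sigma_0,\eta]=x_2+x_3-x_1-x_4,\\
 \sigma_1\eta+\eta\sigma_0=\sigma_0\eta+\eta\sigma_1=x_2-x_4 .
\end{gathered}
\end{equation}
The saddle maps are the odd maps
\[
 f=\bp\otimes1-\bq\otimes\eta\colon Y_0\to Y_1,\qquad
 g=\bq\otimes1-\bp\otimes\eta\colon Y_1\to Y_0 .
\]

\begin{lemma}\label{lem:fg}
We have $[d,f]=0$ and $[d,g]=0$. The composite $gf$ is homotopic to
multiplication by $x_1+x_4$, by a $B$-linear homotopy.
\end{lemma}

\begin{proof}
By \eqref{eq:pq} and \eqref{eq:eta},
\begin{align*}
 [d,\bp\otimes1]&=(x_2-x_4)\,\bq\otimes1+(x_3-x_1)\,\bp\otimes\eta
   =[d,\bq\otimes\eta] &&\text{on $Y_0$},\\
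 [d,\bq\otimes1]&=(x_2-x_4)\,\bp\otimes1+(x_1-x_3)\,\bq\otimes\eta
   =[d,\bp\otimes\eta] &&\text{on $Y_1$}.
\end{align*}
This proves the first assertion. Next, the sign rule gives
\[
  gf=(\bp\bq+\bq\bp)\otimes1+(\bp^2-\bq^2)\otimes\eta .
\]
The map $\bp\bq+\bq\bp$ is $x_1+x_4$ on $F_0$ and $x_2+x_3$ on $F_2$. If $\pi$
is the projection of $T_0$ onto $F_2$, then $[\tau,\pi]=\bp^2-\bq^2$. Hence
\[
 [d,\pi\otimes\eta]=(\bp^2-\bq^2)\otimes\eta+(x_2+x_3-x_1-x_4)\,\pi\otimes1
   =gf-(x_1+x_4). \qedhere
\]
\end{proof}

Let $Y$ be the cone of $f$. That is, $Y$ is the crossing module $Y_0\oplus Y_1$
with differential $d+f$.

\begin{lemma}\label{lem:cone}
There is a collapse from $Y$ to a crossing module whose underlying $B$-module
is $M_\times\otimes U$ and whose differential vanishes modulo
$(x_1,\dots,x_4)$.
\end{lemma}

\begin{proof}
For $\xi\in U$ we have
\[
 f(e_0\otimes\eta\xi)=p_4e_3\otimes\eta\xi-q_1e_1\otimes\xi,\qquad
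 f(e_2\otimes\xi)=p_2e_1\otimes\xi+q_3e_3\otimes\eta\xi .
\]
So, after changing basis by $\eta$ in the summands $F_0\otimes U$ and
$F_3\otimes U$, the map $f$ is the third map of Lemma~\ref{lem:res} tensored
with the identity of $U$. It is therefore injective, with cokernel
$M_\times\otimes U$.

The projection from $Y$ to this cokernel has kernel $Y_0\oplus f(Y_0)$. The
kernel is contracted by the map which is zero on $Y_0$ and $f^{-1}$ on
$f(Y_0)$.

Finally, every coefficient of the differential of $Y_1$ is a linear combination
of the $x_i$ and of monotone paths of length two. By \eqref{eq:table}, each
such path acts on $M_\times$ as a multiple of some $x_i$.
\end{proof}

\section{The cube}\label{sec:cubes}

\subsection{Grid complexes with coefficients}\label{sec:coeff}

Return to the diagram $\Gamma$ of section~\ref{sec:standard}, and take a
separate copy of $R$ and $B$ for each block $c=1,\dots,N$. In each block, give
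the squares of the upper row the weights $p_1,\dots,p_4$, and those of the
lower row the weights $q_1,\dots,q_4$. Outside the blocks, keep the weights of
section~\ref{sec:complete}. The weight of a rectangle then factors as
\[
  w(r)=w'(r)\,w_1(r)\cdots w_N(r).
\]
Here $w_c(r)$ comes from block $c$, and $w'(r)$ lies in the polynomial ring
$P'$ on the markings outside the blocks.

Fix a block $c$. Label the three vertical circles through its interior $1,2,3$
from left to right, and label all the other vertical circles $0$. A state $\y$
has one point on the horizontal circle through the middle of the block. Let
$j_c(\y)$ be the label of the vertical circle through that point. For a
rectangle $r$ from $\y$ to $\z$, we claim that
\[
  w_c(r)\in B\bigl(j_c(\y),j_c(\z)\bigr).
\]
If the middle circle contains the bottom edge of $r$, the point moves to the
right, and $w_c(r)$ is the corresponding path of $p$'s. If it contains the top
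edge, the point moves to the left, and $w_c(r)$ is the corresponding path of
$q$'s. Otherwise the point stays fixed. In that case $r$ contains both or
neither of the squares in each column of the block, so $w_c(r)\in R$.

There are $2n-2N$ segments which are not rows of a block. Choose a space $S'$ of
dimension $2^{n-N}$ with operators $\gamma_e$ for these segments, as in
\eqref{eq:cliff}. Given crossing modules $(Z_c,d_c)$, one for each block,
define the $P$-module
\[
 G(Z_1,\dots,Z_N)=\bigoplus_{\y}\ \y\otimes Z_1(j_1(\y))\otimes\dots\otimes
 Z_N(j_N(\y))\otimes S'\otimes P' .
\]
The formula for $\partial_w$ makes sense on this module, with $w_c(r)$ acting
on $Z_c$. Put
\[
  D=\partial_w+\sum_cd_c+\sum_e\lambda_e\gamma_e ,
\]
where $e$ runs over the $2n-2N$ segments just mentioned.

Distinct terms in $D$ anticommute, because the $d_c$ are $B$-linear. Formula
\eqref{eq:curv} still holds, because a path acts through its monomial. The two
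rows of block $c$ contribute $p_1p_2p_3p_4+q_1q_2q_3q_4$ to $\partial_w^2$, and
adding $d_c^2$ turns this into $\frac12(x_1^2+\dots+x_4^2)$. A column through a
block has weight $p_iq_ix_b=x_ix_b$, as it did before. So $D^2=0$, by the same
cancellation as in section~\ref{sec:complete}.

A $B$-linear map $\phi$ in any one argument induces a $P$-linear map on $G$,
and $[D,\phi]$ is the map induced by $[d_c,\phi]$. Thus $G$ preserves chain
maps and homotopies. In particular, if the modules in question are free over
$R$, a collapse induces a surjection onto a free $P$-module, with contractible
kernel. This surjection splits as a map of $P$-modules. It therefore induces an
isomorphism on homology, and continues to do so modulo $\fm$.

\begin{definition}
The complex of Proposition~\ref{prop:main} is $C=G(Y,\dots,Y)$.
\end{definition}

\subsection{Setting all the variables to zero}

\begin{proof}[Proof of Proposition~\ref{prop:main}(a)]
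Apply the collapse of Lemma~\ref{lem:cone} at each block, and reduce modulo
$\fm$. Only the term $\partial_w$ of the differential survives. Since
$U^{\otimes N}\otimes S'$ has dimension $2^n$, the result is the sum of $2^n$
copies of a weighted grid complex over $k$. By \eqref{eq:table}, its weights
are those of $\widetilde G(\Gamma)$, except that one unmarked square in each
block has weight $-1$.

Let $s$ be such a square. The row and the column of $s$ are segments of the
same knot, so we can choose an arc of $K$ running from one to the other. Let
$\chi$ be $-1$ on $s$ and on the markings at the corners of this arc, and $1$
elsewhere. Every row and column contains an even number of these squares. The
markings have weight zero, so Lemma~\ref{lem:gauge} changes the weight of $s$
to $1$ and alters nothing else.

After doing this for each block, we have $2^n$ copies of $\widetilde
G(\Gamma)$. The assertion now follows from (G1).
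\end{proof}

\subsection{The vertices}\label{sec:vertices}

Since $Y$ is a cone, $C$ is a cube:
\[
 C=\bigoplus_{v\in\{0,1\}^N}C_v,\qquad C_v=G(Y_{v_1},\dots,Y_{v_N}).
\]
Its differential is the sum of the differentials of the $C_v$ and the maps
induced by $f$ along the edges.

By Lemma~\ref{lem:smooth}, there is a $P$-linear quasi-isomorphism
\begin{equation}\label{eq:vertex}
  C_v\longrightarrow G(M_{v_1}\otimes U,\dots,M_{v_N}\otimes U)=C(\Gamma_v).
\end{equation}
To see the equality, take $S=U^{\otimes N}\otimes S'$. The weights in
\eqref{eq:table} are those of $\Gamma_v$, and $\sigma_{v_c}$ supplies the terms
$\lambda_e\gamma_e$ for the two rows of block $c$.

Give the arrows degree $1$, and give the $e_j$, $U$ and $S'$ degree $0$. Assign
degrees to the states by applying Lemma~\ref{lem:degree} to the weights of
section~\ref{sec:coeff}. The differential of $C_v$ then has degree $2$, and $f$
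and $g$ have degree $1$. So each $H(C_v)$ is a graded $P$-module, and the maps
$f_*$ and $g_*$ along the edges are homogeneous. We shall not need
\eqref{eq:vertex} to respect degrees.

\section{Unlinks and the second page}\label{sec:unlinks}

\subsection{The homology of an unlink}

Let $\Delta$ be a grid diagram of size $n$ for an unlink of $\ell$ components.
Take a variable $X_i$ for each component, and put
\[
 A(\Delta)=k[X_1,\dots,X_\ell]\big/(X_2^2-X_1^2,\dots,X_\ell^2-X_1^2).
\]
Write this ring as $P/I$, by sending $x_a$ to the variable of the component
through $a$. It is free over $k[X_1]$ on the square-free monomials in
$X_2,\dots,X_\ell$. It follows that a homogeneous element of $A(\Delta)$ is zero
if it vanishes at all the points $(1,\pm1,\dots,\pm1)$.

\begin{proposition}\label{prop:unlink}
There is an isomorphism of $P$-modules $H(C(\Delta))\cong A(\Delta)$.
\end{proposition}

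\begin{proof}
Write $A=A(\Delta)$, $H=H(C(\Delta))$ and $m=2n-1$. By Lemma~\ref{lem:degree},
the differential of $C(\Delta)$ is homogeneous, so $H$ is a finitely generated
graded $P$-module.

\emph{Step 1: the ideal $I$ acts by null-homotopic maps.}
We have $[D,\gamma_e]=\pm\lambda_e$ for each segment $e$. Next, take a row
belonging to component $i\ge2$ and a column belonging to component $1$. They
meet in an unmarked square. Changing the weight of that square from $1$ to $t$
gives an operator $D_t$ with
\[
  D_t^2=(t-1)\,\omega_i,\qquad \omega_i=w(\text{row})-w(\text{column}),
\]
by \eqref{eq:curv}. Differentiating at $t=1$ shows that $\omega_i$ is
null-homotopic. Modulo the $\lambda_e$, we have $\omega_i=X_i^2-X_1^2$.

Now list the $\lambda_e$, omitting one segment from each component, and follow
them by $\omega_2,\dots,\omega_\ell$. This is a regular sequence of length
$(2n-\ell)+(\ell-1)=m$ which generates $I$. Divide $C(\Delta)$ by its terms one
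at a time. At each stage we take the cokernel of an injective, null-homotopic
map. That cokernel is quasi-isomorphic to the cone of the map, and the cone is
isomorphic to the sum of two copies of the preceding complex. Hence
\begin{equation}\label{eq:double}
  H\bigl(C(\Delta)\otimes_PA\bigr)\cong H^{\oplus2^m}
\end{equation}
as $P$-modules.

\emph{Step 2: the complex with all weights equal to $1$.}
Let $J_n$ be the sum of $2^n$ copies of the grid complex over $k$ in which every
square has weight $1$. It depends only on $n$. We claim that
$\dim H(J_n)=2^m$.

To prove this, apply Step 1 to a diagram $\Delta$ of size $n$ for the unknot,
so that $A=k[X]$. Setting $X=0$ in $C(\Delta)\otimes_PA$ gives $2^n$ copies of
$\widetilde G(\Delta)$, with total homology of dimension $2^m$ by (G1). By
\eqref{eq:double}, the dimensions of the kernel and cokernel of $X$ on $H$
therefore add up to $1$. As $H$ is a finitely generated graded $k[X]$-module,
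this forces $H\cong k[X]$. Setting $X=1$ instead gives $J_n$, and the claim
follows from \eqref{eq:double}.

\emph{Step 3: the general case.}
Cancel non-zero constant entries in the matrix of $D$ until none remain. This
yields a homotopy equivalent complex $C'$ of free $P$-modules, whose
differential has homogeneous entries lying in $\fm$. By (G2),
\[
 \rank_PC'=\dim H\bigl(C(\Delta)/\fm C(\Delta)\bigr)\le2^n\cdot2^{n-1}=2^m .
\]
Specialize the variables at any point $(X_1,\dots,X_\ell)=(1,\pm1,\dots,\pm1)$.
The $\lambda_e$ vanish there, and each row and column has weight $1$. By
Lemma~\ref{lem:gauge}, the complex $C(\Delta)$ becomes isomorphic to $J_n$,
whose homology has dimension $2^m$.

So $C'$ has rank exactly $2^m$, and its differential vanishes at each of these
points. Its entries are homogeneous, so they lie in $I$. Thus $C'\otimes_PA$
has zero differential, and \eqref{eq:double} becomes
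\[
  A^{\oplus2^m}\cong H^{\oplus2^m}.
\]
It follows that the annihilator of $H$ is $I$, and that $H/\fm H$ has dimension
$1$. By the graded Nakayama lemma, $H\cong P/I$.
\end{proof}

\subsection{Merging and splitting}

Put $A_v=A(\Gamma_v)$. By \eqref{eq:vertex} and Proposition~\ref{prop:unlink},
the graded module $H(C_v)$ is isomorphic to $A_v$. The graded Nakayama lemma
provides a homogeneous generator. We fix one, and use it to identify $H(C_v)$
with $A_v$.

Along an edge of the cube, either two circles merge or one circle splits. Of
the two rings at the ends of the edge, let $A_+$ be the one with more circles.
Let $X,X'$ be its variables for the two circles involved. The other ring is
$A_-=A_+/(X-X')$. There are two \emph{standard maps}: the quotient map
$A_+\to A_-$, and the map $A_-\to A_+$ given by multiplication by $X+X'$.

\begin{lemma}\label{lem:edge}
Along every edge, $f_*$ is a non-zero scalar multiple of the standard map.
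\end{lemma}

\begin{proof}
The maps $f_*$ and $g_*$ go between $A_+$ and $A_-$ in opposite directions, and
both are $P$-linear and homogeneous. The one from $A_+$ to $A_-$ is therefore
$b$ times the standard map, for some homogeneous $b\in P$.

The one from $A_-$ to $A_+$ sends $1$ to an element annihilated by $X-X'$. Now
$A_+$ is free, with basis $1,X'$, over the subring generated by the other
variables. In this basis one sees at once that the annihilator of $X-X'$ is
generated by $X+X'$. So this map is $a$ times the standard map, for some
homogeneous $a\in P$.

In either order, we obtain $g_*f_*(1)=ab(X+X')$ in the ring $A_v$ at the start
of the edge. By Lemma~\ref{lem:fg}, we also have $g_*f_*(1)=x_1+x_4$. The
markings $1$ and $4$ lie on different arcs of smoothing $0$. Hence $x_1+x_4$ is
$X+X'$ for a merge, and is $2X=X+X'$ for a split. In both cases it is non-zero
in $A_v$. Comparing degrees shows that $a$ and $b$ are non-zero constants.
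\end{proof}

\subsection{The reduced Khovanov complex}

\begin{proof}[Proof of Proposition~\ref{prop:main}(b)]
The standard maps commute around each square face of the cube. Their composites
are non-zero, as one sees by applying them to $1$ and setting all the variables
equal to $1$. The maps $f_*$ anticommute around each face, since $D^2=0$.

Divide the scalars of Lemma~\ref{lem:edge} by the signs that Khovanov assigns to
the edges. By the preceding paragraph, the quotients form a $1$-cocycle on the
cube with values in $k^\times$. The cube is contractible, so this is a
coboundary. After rescaling the generators of the $H(C_v)$, we may therefore
assume that each $f_*$ is the standard map with Khovanov's sign.

Choose a marking outside the blocks as the basepoint of $K$, and let $x_*$ be
its variable. Filter $C/x_*C$ by $v_1+\dots+v_N$. Multiplication by $x_*$ is
injective on both $C_v$ and $A_v$. The first page of the spectral sequence is
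therefore
\[
  E_1=\bigoplus_vH(C_v/x_*C_v)=\bigoplus_vA_v/x_*A_v ,
\]
and $d_1$ is induced by the maps $f_*$.

The ring $A_v/x_*A_v$ is the tensor product of one copy of $k[X]/(X^2)$ for
each circle of $\Gamma_v$, with $X$ set to zero on the circle through the
basepoint. A merge acts by multiplication. A split acts by $1\mapsto X+X'$ and
$X\mapsto XX'$. These are Khovanov's maps.

All the crossings were put in the same position, so our smoothing $0$ is of the
same type at each of them. Hence $(E_1,d_1)$ is the reduced Khovanov complex
over $k$ of either $K$ or its mirror image, according to the convention for
naming smoothings. The complexes of a knot and its mirror are dual, so in both
cases $\dim E_2=\rank\Khr(K)$.
\end{proof}

This completes the proof of Proposition~\ref{prop:main}, and with it the proof
of Theorem~\ref{thm:main}.

\begin{remark}
Theorem~\ref{thm:main} implies detection with coefficients in any field, by the
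universal coefficient theorem. On the other hand, \eqref{eq:square} requires
division by $2$, so the argument does not recover the rank inequality over
$\Z/2$ proved in \cite{Nahm}.
\end{remark}

\end{document}
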